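\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prob}{Problem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{lemW}{Lemma W}
\newtheorem*{lemF}{Lemma F}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\cu}[1]{\mathcal{#1}}
\def\R{\mathbb R}\def\C{\mathbb C}\def\F{\mathbb F}\def\E{\mathbb E}
\def\e{\mathrm e}\def\di{\mathrm d}
\def\dd{\mathsf d}\def\rr{\mathsf r}\def\GG{\mathsf G}\def\vv{\mathbf v}
\def\Pr{\operatorname{Prob}}\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}\def\Re{\operatorname{Re}}

\title[Localization on the scale $W^2$]{Eigenvector localization on the scale $W^2$ for random band matrices with general hopping}
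\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Block tridiagonal matrices with $W\times W$ Wigner blocks on the diagonal are shown to satisfy Schenker's fractional moment bound with the conjectured exponent $\mu=2$, uniformly over all real energies. The Wigner entries need only four moments and a bounded, lower semicontinuous density. The off-diagonal blocks may be deterministic, triangular or singular, provided a positive proportion of their singular values is of order one. Band matrices with Gaussian or uniformly distributed entries are included. The eigenvector correlator is bounded by $C\e^{-c|x-y|/W^2}$, with no power of $W$ in front, so localization holds as soon as $W^2/N\to0$.
\end{abstract}
\maketitle

\section{Introduction}
The eigenvectors of a large Hermitian random matrix of band width $W$ are expected to occupy at most of order $W^2$ coordinates \cite{CMI,FM}. The first polynomial bound is due to Schenker \cite{Sch}. He proved that, on compact energy intervals, fractional moments of the resolvent decay on a scale $W^\mu$. His argument draws only on the randomness near the diagonal, and it tolerates densities with jumps. It gives $\mu=8$ for Gaussian entries and $\mu=9$ for uniform entries, and Problem~1 of \cite{Sch} asks whether $\mu=2$ is possible. The later proofs of smaller exponents, reviewed in \S\ref{sec:lit}, rely on Gaussian structure or on smooth randomness in every entry of the off-diagonal blocks.

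Here the exponent $\mu=2$ is obtained without either. Let $N=nW$, write $\phi=(\phi_1,\dots,\phi_n)$ with blocks of length $W$, and define $X=X_{W;N}$ by
\begin{equation}\label{eq:X}
(X\phi)_k\ =\ T_{k-1}^\dagger\phi_{k-1}+(V_k+A_k)\phi_k+T_k\phi_{k+1},\qquad \phi_0=\phi_{n+1}=0 .
\end{equation}
The $V_k$ are independent real or complex Wigner matrices, the $A_k$ are bounded deterministic Hermitian matrices, and the $T_k$ are the \emph{hopping} blocks. The assumptions are stated in \S\ref{sec:band}. They allow any deterministic hopping with $\norm{T_k}\le\Lambda$ and $\tr T_k^\dagger T_k\ge W/\Lambda$. They also allow random lower triangular $T_k$, which gives the usual band matrix with independent entries for $|x-y|<W$. Let $G=(X-\lambda)^{-1}$.

\begin{thm}\label{thm:res}
Under Assumptions \ref{ass:V} and \ref{ass:T} there is $W_0$ with the following property. For each $s\in(0,1)$ there are $C_s<\infty$ and $\alpha_s>0$ such that
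\begin{equation}\label{eq:main}
\E\,|\ip{\mathbf e_x,G\mathbf e_y}|^s\ \le\ C_sW^{s/2}\,\e^{-\alpha_s|x-y|/W^2}
\end{equation}
for all $W\ge W_0$, all $n$, all $\lambda\in\R$ and all $x,y\in\{1,\dots,N\}$.
\end{thm}

\begin{rem}
The scale $W^2$ matches the delocalization results \cite{YY,ER,Yin}. The factor $W^{s/2}$ cannot be lowered in this generality. Take $n=1$, a GOE block with limiting spectrum $[-2,2]$, $A_1=3\mathbf e_1\mathbf e_1^\dagger$ and $\lambda=10/3$. The Schur complement formula then shows that $1/\ip{\mathbf e_1,G\mathbf e_1}$ is typically $O(W^{-1/2})$.
\end{rem}

For eigenvectors the power of $W$ can be removed. The eigenvalues $\lambda_k$ of $X$ are almost surely simple, since the discriminant is a nonzero polynomial in the diagonal entries. Let $\vv_k$ be the normalized eigenvectors.

\begin{thm}[Eigenvector localization]\label{thm:vec}
Under Assumptions \ref{ass:V} and \ref{ass:T} there are $C,c,W_0>0$ such that the following hold for all $W\ge W_0$ and all $n$.
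\begin{enumerate}
\item Let $\varphi,\varphi'$ be unit vectors such that $y-x\ge R$ whenever $\varphi(x)\varphi'(y)\ne0$. Then
\begin{equation}\label{eq:corr}
\E\sum_{k=1}^N|\ip{\varphi',\vv_k}\ip{\vv_k,\varphi}|\ \le\ C\e^{-cR/W^2}.
\end{equation}
\item One has
\begin{equation}\label{eq:moment}
\frac1N\,\E\sum_{k=1}^N\ \sum_{x,y}\e^{c|x-y|/W^2}|\vv_k(x)|^2|\vv_k(y)|^2\ \le\ C .
\end{equation}
\end{enumerate}
\end{thm}

The sum in \eqref{eq:corr} dominates $\sup_t|\ip{\varphi',\e^{\mathrm itX}\varphi}|$. By \eqref{eq:moment}, if $W^2/N\to0$ at any rate, then all but a vanishing fraction of the eigenvectors have mass $1-o(1)$ on an interval of length $o(N)$.

\subsection{Sketch of the proof}
The framework is that of \cite{Sch}, where it is credited to a suggestion of Aizenman. An a priori bound on the resolvent (Lemma W) is combined with an improvement of H\"older's inequality (Lemma F).

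Eliminating the blocks from left to right produces a Markov chain $(\Sigma_k,u_k)$, made of a self-energy and a source vector. Lemma F amounts to showing that $\log\norm{u_k}$ gains variance of order $1/W$ per block, even when the final self-energy and the final direction of $u_k$ are prescribed. This rests on three observations.
\begin{enumerate}
\item Dilation of $u$ at fixed $\Sigma$ is generated by a bounded rank two perturbation of $X$ on two adjacent blocks. This perturbation changes the hopping, which we are not free to vary.
\item A perturbation acts only through its quadratic form on solutions of the eigenvalue equation. On solutions, a form on two blocks can be traded for a \emph{block diagonal} form on three blocks, of comparable Hilbert--Schmidt norm. Integration by parts in such a direction costs a factor $\sqrt W$.
\item With a rough density one can move most of the entries of $V_k$, though not all. The part of the perturbation that is not realized is handed to the next three blocks, and so on. This remainder decays geometrically.
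\end{enumerate}
No local semicircle law is used, so the bulk and the edges are treated alike.

In \S\ref{sec:band} we state the assumptions and the two lemmas, and deduce Theorem \ref{thm:res}. Theorem \ref{thm:vec} is deduced in \S\ref{sec:vec}. The estimates behind the second observation are proved in \S\ref{sec:sol}, and Lemma F in \S\ref{sec:fl}. Examples are given in \S\ref{sec:ens}. The appendix proves a lemma on a single Wigner block.

\subsection{Remarks on the literature and open problems}\label{sec:lit}
For Gaussian models the exponent was lowered to $7$ by Peled, Schenker, Shamis and Sodin \cite{PSSS}. It was lowered to $4$ by Chen and Smart \cite{CS} and by Cipolloni, Peled, Schenker and Shapiro \cite{CPSS}.

Drogin \cite{D1} established $\mu=2$ on compact energy intervals, with a prefactor $W^C$. His matrices are real, their blocks $T_k$ are full, and all entries have everywhere positive densities $\rho$ with $(\log\rho)''$ bounded. The fluctuations come from varying $T_k$, and he lists triangular blocks and bounded entries as open cases. For GOE blocks and $T_k=I$, Drogin \cite{D2} then bounded the Lyapunov gaps below by $c/W$. For GUE blocks and scalar hopping of any strength, Yin \cite{Yin} determined the bulk localization length up to factors $W^\epsilon$.

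The papers \cite{D2,Yin} are the closest in method. They too produce fluctuations by varying the diagonal blocks, and \cite{D2} bounds a Malliavin covariance from below by a net argument. Passing an uncorrected remainder forward in time, with a regularized least squares control, is an idea of Hairer and Mattingly \cite{HM}. The appendix adapts arguments familiar from Rudelson and Vershynin \cite{RV}. The new points are the three-block estimate for non-invertible hopping, the treatment of rough densities, and the removal of the prefactor in Theorem \ref{thm:vec}.

Assumption \ref{ass:V} covers every Wigner law to which the theorem of \cite{Sch} applies; see \S\ref{sec:ens}. For the hopping we fall short of that theorem, which needs no lower bound on $T_k$. Very weak or very strong scalar hopping, as in \cite{Yin}, is not covered. Entries without a density are not treated either.

\begin{prob}
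Does \eqref{eq:main} hold for every deterministic hopping with $\norm{T_k}\le\Lambda$, for instance of rank $o(W)$?
\end{prob}

\section{Band matrices}\label{sec:band}
All matrices are over $\F=\R$ or $\C$, and $\beta=\dim_\R\F$. Fix $\gamma\in(0,1)$ and $\Lambda\ge1$, and put $\kappa=\gamma W$.

\begin{ass}\label{ass:V}
The $A_k$ are deterministic and Hermitian, with $\norm{A_k}\le\Lambda$. The $V_k$ are independent copies of a Hermitian matrix $V=W^{-1/2}(v_{ab})$ whose entries with $a\le b$ are independent. The diagonal entries have density $h$ on $\R$, and the others have density $g$ on $\F$. Both densities are bounded and lower semicontinuous, and
\[
\int v^2h(v)\,\di v<\infty,\qquad\int|v|^4g(v)\,\di v<\infty,\qquad\int v\,g(v)\,\di v=0 .
\]
\end{ass}

Call a $W\times W$ matrix \emph{regular} if at most $\kappa$ of its singular values exceed $\Lambda$ and at least $20\kappa$ of them are $\ge\gamma$.

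\begin{ass}\label{ass:T}
The $T_k$ are independent of each other and of the $V_k$. Each satisfies $\E\norm{T_k}^2\le\Lambda^2$ and is regular with probability at least $1-\Lambda/W$.
\end{ass}

Throughout, $W$ is large. Constants $C,c$ depend only on $h,g,\gamma,\Lambda$ and on parameters fixed in the statement at hand. We write $\norm\cdot$ for the Euclidean and operator norms, and $\norm\cdot_2$ for the Hilbert--Schmidt norm. Inner products are antilinear in the first argument. The restriction of $X$ to the blocks $a,\dots,b$ is $X_{[a,b]}$, and $G_{[a,b]}(i,j)$ denotes a block of $(X_{[a,b]}-\lambda)^{-1}$.

We use Lata{\l}a's inequality \cite{Lat} in the form
\begin{equation}\label{eq:Lat}
\E\norm Y\ \le\ C\sqrt W\max_{a,b}\big(\E|Y_{ab}|^4\big)^{1/4}
\end{equation}
for $W\times W$ matrices with independent centered entries. Applied to the two triangular parts of $V$, it gives $\E\norm V\le C$, since the diagonal part has norm at most $(W^{-1}\sum_av_{aa}^2)^{1/2}$.

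\begin{lemW}
Let $Y=Y_0+W^{-1/2}\operatorname{diag}(v_x)$, where $Y_0$ is a fixed Hermitian matrix of size $N'$ and the $v_x$ are independent with density $h$. For every interval $I$ and integer $j\ge1$,
\begin{equation}\label{eq:Min}
\Pr(Y\text{ has at least $j$ eigenvalues in }I)\ \le\ (C\sqrt WN'|I|)^j .
\end{equation}
For every set $\cu S$ of indices and $0<s<1$,
\begin{equation}\label{eq:Weg}
\E\norm{1_{\cu S}Y^{-1}1_{\cu S}}^s\ \le\ C_s(\sqrt W|\cu S|)^s .
\end{equation}
\end{lemW}
\begin{proof}
The bound \eqref{eq:Min} is the Wegner--Minami estimate in its general form \cite{BHS,CGK}. Condition on the $v_x$ with $x\notin\cu S$. The Schur complement of $Y$ on $\cu S$ then has the same form, so \eqref{eq:Min} with $j=1$ gives $\Pr(\norm{1_{\cu S}Y^{-1}1_{\cu S}}>t)\le C\sqrt W|\cu S|/t$. Integration gives \eqref{eq:Weg}.
\end{proof}

The lemma applies to every resolvent below, after conditioning on all variables other than the relevant diagonal entries of the $V_k$.

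A \emph{state} is a pair $(\Sigma,u)$, with $\Sigma$ a Hermitian $W\times W$ matrix and $u\in\F^W$. With $D_k=V_k+A_k-\lambda$, states evolve by
\begin{equation}\label{eq:rec}
\Gamma_k=D_k-\Sigma_k,\qquad\Sigma_{k+1}=T_k^\dagger\Gamma_k^{-1}T_k,\qquad u_{k+1}=-T_k^\dagger\Gamma_k^{-1}u_k .
\end{equation}
All inverses exist almost surely. Let $\GG=(X_{[k,l]}-\lambda-\Sigma_k)^{-1}$, with $\Sigma_k$ acting in block $k$. Gaussian elimination gives
\begin{equation}\label{eq:elim}
\Sigma_{l+1}=T_l^\dagger\GG(l,l)T_l,\qquad u_{l+1}=-T_l^\dagger\GG(l,k)u_k .
\end{equation}
If $\varphi$ is supported in the blocks $\le i$, start from $\Sigma_{i+1}=T_i^\dagger G_{[1,i]}(i,i)T_i$ and $u_{i+1}=-T_i^\dagger(G_{[1,i]}\varphi)_i$. Then for $k>i$ and $\varphi'$ supported in the blocks $\ge k$,
\begin{equation}\label{eq:Gu}
\ip{\varphi',G\varphi}=\ip{\varphi',\widehat Gu_k},\qquad\ip{\varphi',G\varphi'}=\ip{\varphi',\widehat G\varphi'},\qquad\widehat G=(X_{[k,n]}-\lambda-\Sigma_k)^{-1}.
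\end{equation}

Lemma F concerns a very slightly perturbed matrix. Put
\[
M=\lceil\log^2W\rceil,\qquad\tau=\exp(-\log^{3/2}W).
\]
A \emph{window} is a set of $6M+2$ consecutive blocks. To \emph{smooth} a window with last block $k$, replace $T_k$ by $T_kU$, where $U=1+\tau Z$, and add $-\tau Z'$ to the diagonal block $k+1$. Here $Z$ and $Z'=Z'^\dagger$ are fresh random matrices, whose real coordinates are independent with a fixed smooth density supported in $[-1,1]$. We count $\tau Z'$ as part of $\Sigma_{k+1}$. Smoothing thus acts on the state by
\begin{equation}\label{eq:smooth}
(\Sigma,u)\ \mapsto\ (U^\dagger\Sigma U+\tau Z',\ U^\dagger u).
\end{equation}
The smoothed matrix and its resolvent are denoted $\widetilde X$ and $\widetilde G$.

\begin{lemF}
Fix $\lambda_0<\infty$ and $0<r<s$, and let $|\lambda|\le\lambda_0$. Run \eqref{eq:rec} through consecutive smoothed windows, with $\ell$ blocks in total, and let $(\Sigma,u)$ be the final state. Let $w=w(\Sigma)\ge0$ and $\Phi=\Phi(\Sigma,u)\ge0$, where $\Phi(\Sigma,au)=a\Phi(\Sigma,u)$ for $a\ge0$. The initial state and the functions $w,\Phi$ may be random, provided they are jointly independent of the variables used in the windows. Then
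\begin{equation}\label{eq:F}
\E\,w\Phi^r\ \le\ \big(\e^{-c\ell/W}\,\E w+\e^{-c\ell/M}\sup w\big)^{1-r/s}\big(\E\,w\Phi^s\big)^{r/s}.
\end{equation}
\end{lemF}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Put $q=1/10$. Smoothing over at most $W^2$ blocks is harmless. Indeed $\widetilde X-X$ lives on $W^{O(1)}$ sites, and $\E\norm{\widetilde X-X}\le\tau W^{O(1)}$. Use $\widetilde G-G=-G(\widetilde X-X)\widetilde G$, H\"older's inequality and \eqref{eq:Weg}. The change in a block of a resolvent, or in $u_{l+1}/\norm{u_k}$ in \eqref{eq:elim}, then has $q$-th moment at most $\tau^qW^{O(1)}=o(1/W)$.

We claim that, from any state at block $k$,
\begin{equation}\label{eq:contr}
\E\norm{u_{k+\ell}}^q\ \le\ W^{-1}\norm{u_k}^q .
\end{equation}
Here $\ell=\lceil\sqrt W\rceil$ if $|\lambda|>\lambda_0$, for a suitable constant $\lambda_0$, and $\ell$ is a suitable integer $\le CW\log W$ if $|\lambda|\le\lambda_0$.

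For the first case put $l=k+\ell-1$, and cut the interior of $[k,l]$ into disjoint runs of $\lfloor\frac14\log_2W\rfloor$ blocks. Each block satisfies $\norm{V_j}+\norm{T_j}\le C$ with probability at least $1/2$. So, except with probability $\exp(-W^{1/5})$, some run $[a,b]$ consists of such blocks. For that run the Neumann series gives $\norm{G_{[a,b]}(b,a)}\le(C/\lambda_0)^{b-a}$, which is below any prescribed negative power of $W$ if $\lambda_0$ is large. Two applications of the resolvent identity give
\[
\GG(l,k)=G_{[a,l]}(l,b+1)\,T_b^\dagger\,G_{[a,b]}(b,a)\,T_{a-1}^\dagger\,\GG(a-1,k).
\]
Insert this in \eqref{eq:elim}, sum over the runs, and bound the other five factors by H\"older's inequality and \eqref{eq:Weg}. On the exceptional event use Cauchy--Schwarz and \eqref{eq:Weg}. This proves \eqref{eq:contr} for $|\lambda|>\lambda_0$.

For $|\lambda|\le\lambda_0$ apply Lemma F with $w=1$, $\Phi=\norm u$ and $(r,s)=(q,2q)$. With \eqref{eq:elim} and \eqref{eq:Weg}, it bounds the smoothed version of the left side of \eqref{eq:contr} by $W^{O(1)}\e^{-c\ell/W}\norm{u_k}^q$. Take for $\ell$ a multiple of the window length near $CW\log W$, with $C$ large, and remove the smoothing.

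Now let $x<y$ and $\varphi=\mathbf e_x$. Iterate \eqref{eq:contr} between the blocks of $x$ and $y$, using the Markov property. At the two ends use \eqref{eq:Gu} and \eqref{eq:Weg}. The result is
\begin{equation}\label{eq:crude}
\E|\ip{\mathbf e_y,G\mathbf e_x}|^q\le W^{O(1)}\e^{-c|x-y|/\ell_*},\qquad
\ell_*=\begin{cases}W^2,&|\lambda|\le\lambda_0,\\ W^{3/2},&|\lambda|>\lambda_0.\end{cases}
\end{equation}

Consider \eqref{eq:main} with $s=q$. For $|x-y|\le W^2$ it follows from \eqref{eq:Weg} with $\cu S=\{x,y\}$. At larger distances it follows from \eqref{eq:crude}, unless $|\lambda|\le\lambda_0$ and $|x-y|\le C_1W^2\log W$ for a certain constant $C_1$. In that case fill the gap between $x$ and $y$ with smoothed windows, and apply Lemma F to $\Phi=|\ip{\mathbf e_y,\widetilde G\mathbf e_x}|$. Together with \eqref{eq:Weg} this gives the bound $CW^{q/2}\e^{-c|x-y|/W^2}$. Removing the smoothing costs at most $W^{-1}\le\e^{-|x-y|/(C_1W^2)}$.

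Exponents $s<q$ follow by Jensen's inequality. For $s>q$, interpolate between the exponents $q$ and $(1+s)/2$, using \eqref{eq:Weg} for the latter.
\end{proof}

\section{Eigenvectors}\label{sec:vec}
In this section Theorem \ref{thm:vec} is deduced from Lemmas W and F. By linearity we may take $\varphi,\varphi'\in\F^N$, of norm at most one. Write
\[
\cu Q(X,I)=\sum_{\lambda\in I}|\ip{\varphi',\Pi_\lambda\varphi}|\ \le\ 1,
\]
where $\Pi_\lambda$ is the eigenprojection of $X$ at $\lambda$.

We recall some facts on rank one perturbations \cite[Chapters 5 and 7]{AW}. Let $\mu_v$ be the spectral measure of $\varphi'$ for $X_v=X+v\varphi'\varphi'^\dagger$. The function $\Phi(\lambda)=|\ip{\varphi',G\varphi}/\ip{\varphi',G\varphi'}|$ does not change when $X$ is replaced by $X_v$, and
\begin{equation}\label{eq:rank1}
\cu Q(X_v,I)=\int_I\Phi\,\di\mu_v,\qquad\int\Phi^2\,\di\mu_v\le1 .
\end{equation}
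The integral of $\mu_v$ over $v\in\R$ is Lebesgue measure. Its average over a centered Cauchy variable $v$ of width $\tau$ has density
\begin{equation}\label{eq:w}
w(\lambda)=\frac1\pi\,\frac{\tau}{\ip{\varphi',G\varphi'}^{-2}+\tau^2}\ \le\ \frac1\tau .
\end{equation}

\emph{A bound with a prefactor.} Let $\varphi=\mathbf e_x$, $\varphi'=\mathbf e_y$ and $t=q/2$. By \eqref{eq:rank1} and H\"older's inequality, $\cu Q(X,I)^{2-t}\le\int_I\Phi^t\di\mu_0$. Averaging over the diagonal entry at $y$ gives
\[
\E\,\cu Q(X,I)^{2-t}\ \le\ C\sqrt W\int_I\E\,\Phi(\lambda)^t\,\di\lambda .
\]
The Schur complement formula at the site $y$ and \eqref{eq:Weg} give $\E|\ip{\mathbf e_y,G\mathbf e_y}|^{-q}\le(1+|\lambda|)W^{O(1)}$. By Cauchy--Schwarz and \eqref{eq:crude}, the integrand is therefore at most $(1+|\lambda|)W^{O(1)}\e^{-c|x-y|/\ell_*}$. The energies $|\lambda|>E$ contribute at most $\E\norm{X\mathbf e_y}/E\le C/E$ to $\E\cu Q$. Choose $E=\exp(c'|x-y|/W^{3/2})$ with $c'$ small. We obtain
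\begin{equation}\label{eq:crudevec}
\E\sum_k|\vv_k(x)\vv_k(y)|\ \le\ W^{O(1)}\e^{-c|x-y|/W^2},
\end{equation}
and the terms with $|\lambda_k|>\lambda_0$ obey the same bound with $W^{3/2}$ in place of $W^2$.

Sum these bounds over the supports of general $\varphi,\varphi'$, and use $\cu Q\le1$ when $R\le W^2$. To prove \eqref{eq:corr} it remains to show
\begin{equation}\label{eq:goal}
\E\,\cu Q(X,I)\le C\e^{-cR/W^2}+C/W\quad\text{for }I=[-\lambda_0,\lambda_0],\quad W^2\le R\le CW^2\log W .
\end{equation}
By \eqref{eq:crudevec} we may assume that $\varphi$ and $\varphi'$ are supported within distance $W^3$ of a gap of length $R$ separating them.

\emph{Stability.} Fill the gap with smoothed windows, so that $\ell\ge R/(2W)$. Let $X'=\widetilde X+v\varphi'\varphi'^\dagger$, with $v$ an independent Cauchy variable of width $\tau$, and let $I'=[-\lambda_0-1,\lambda_0+1]$. We claim that
\begin{equation}\label{eq:stab}
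\E\,\cu Q(X,I)\ \le\ \E\,\cu Q(X',I')+C/W .
\end{equation}

Let $\cu K$ be the set of $k$ with $\lambda_k\in I'$ and $|\ip{\varphi',\vv_k}|\ge\tau$. Since $\sum_y|\vv_k(y)|\ge1$, \eqref{eq:crudevec} gives $\E\sum_k|\ip{\vv_k,\varphi}|\le W^{O(1)}$. So the contribution $\cu R$ of the indices outside $\cu K$ to $\cu Q(X,I')$ has mean at most $\tau W^{O(1)}$.

Let $\cu B$ be the union of the blocks within distance $2W^3$ of the gap. By \eqref{eq:crudevec} and Markov's inequality, the following holds with probability $1-O(1/W)$. Every $\vv_k$ with $k\in\cu K$ has norm at most $\e^{-cW}$ outside $\cu B$, and the hopping blocks leaving $\cu B$ have norm at most $W$. The restrictions of these $\vv_k$ are then almost orthonormal approximate eigenvectors of $X|_{\cu B}$. Put $\eta=\tau^{1/5}$. If two of their eigenvalues are within $\eta$ of each other, then $X|_{\cu B}$ has two eigenvalues within $3\eta$ of a point of $I'$. By \eqref{eq:Min} with $j=2$, this has probability at most $\eta W^{O(1)}$.

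Suppose it does not happen. Fix a smooth function $0\le f_0\le1$, supported in $[-\frac12,\frac12]$, with $f_0(0)=1$. Let $f$ be the sum of the $O(1/\eta)$ functions $f_0((\cdot-\lambda_k)/\eta)$ with $k\in\cu K$ and $\lambda_k\in I$, multiplied by suitable phases. Then $|f|\le1_{I'}$, and
\[
\cu Q(X,I)\ \le\ |\ip{\varphi',f(X)\varphi}|+2\cu R\ \le\ \cu Q(X',I')+C\eta^{-2}\norm{X-X'}+2\cu R .
\]
The last step uses the Fourier representation of $f_0$. Since $\norm{X-X'}\le\tau^{1/2}$ with probability $1-O(1/W)$, \eqref{eq:stab} follows.

\emph{Conclusion.} Define $\Phi$ and $w$ from $\widetilde G$. Averaging \eqref{eq:rank1} over $v$ gives
\[
\E\,\cu Q(X',I')=\int_{I'}\E\,w\Phi\,\di\lambda,\qquad\int w\,\di\lambda\le1,\qquad\int w\Phi^2\,\di\lambda\le1 .
\]
By \eqref{eq:Gu}, Lemma F applies for each $\lambda\in I'$, with $(r,s)=(1,2)$. Cauchy--Schwarz in $\lambda$ and \eqref{eq:w} yield
\[
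\E\,\cu Q(X',I')\ \le\ \big(\e^{-c\ell/W}+|I'|\tau^{-1}\e^{-c\ell/M}\big)^{1/2}.
\]
As $\ell\ge R/(2W)\ge W/2$, this proves \eqref{eq:goal}, and hence \eqref{eq:corr}.

The bound \eqref{eq:moment} is trivial for $N\le W^2$. Otherwise cut $\{1,\dots,N\}$ into consecutive intervals $\cu I_i$ of length $W^2$, the last possibly shorter. Average \eqref{eq:corr} over independent Gaussian vectors supported on $\cu I_i$ and $\cu I_j$. This gives
\[
\E\sum_k\norm{1_{\cu I_i}\vv_k}\,\norm{1_{\cu I_j}\vv_k}\ \le\ CW^2\e^{-c|i-j|};
\]
for $|i-j|\le1$ use Cauchy--Schwarz instead. Each summand is at most one, so it dominates its square. Multiplying by $\e^{c|i-j|/2}$ and summing over $i,j$ gives \eqref{eq:moment}. \qed

\section{Solutions in a window}\label{sec:sol}
We say that an event is \emph{overwhelming} if its probability is at least $1-\exp(-W^c)$. For a matrix $Y$, let $\cu L_b(Y)$ be the span of its left singular vectors with singular value $>b$. Then $\norm{PY}\le b$ for every orthogonal projection $P$ that vanishes on $\cu L_b(Y)$. The next lemma is proved in the appendix.

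\begin{lem}\label{lem:block}
There is a constant $L\ge\Lambda$ such that each of the following events is overwhelming, uniformly in the deterministic matrices involved.
\begin{enumerate}
\item $\dim\cu L_L(V)\le\kappa$.
\item $\dim\cu L_L((V+B)^{-1})\le\kappa$, where $B$ is any Hermitian matrix.
\item $\norm z\le C_b(\norm{Yz}+\norm{P(V+B)z})$ for all $z\in\F^W$. Here $\norm B\le b$, $P$ is an orthogonal projection, and $Y$ has at least $\dim\ker P+3\kappa$ singular values $\ge\gamma$.
\end{enumerate}
\end{lem}

Call $\Sigma$ \emph{tame} if $\dim\cu L_{L^3}(\Sigma)\le3\kappa$. If $T_k$ is regular then, by (2), $\Sigma_{k+1}$ is tame with overwhelming probability, whatever $\Sigma_k$ is. Indeed each of its three factors in \eqref{eq:rec} has norm at most $L$ after a change of rank at most $\kappa$.

Until \S\ref{sec:prF} we work in the following setting. Let $|\lambda|\le\lambda_0$ and $m=6M+1$. Only $V_1,\dots,V_m$ are random, and the initial state and the hopping satisfy
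\begin{equation}\label{eq:setting}
\Sigma_1\text{ is tame},\qquad T_1,\dots,T_m\text{ are regular},\qquad\sum_{k=1}^m\norm{T_k}^2\le100\Lambda^2m .
\end{equation}

For $\phi=(\phi_1,\dots,\phi_{m+1})$ and $t\in\F$ define the \emph{defects}
\[
\dd_1=\Gamma_1\phi_1+T_1\phi_2-tu_1,\qquad\dd_k=T_{k-1}^\dagger\phi_{k-1}+D_k\phi_k+T_k\phi_{k+1}\quad(2\le k\le m).
\]
We call $(\phi,t)$ a \emph{solution} if all defects vanish. Gaussian elimination gives
\begin{equation}\label{eq:defect}
\Gamma_k\phi_k+T_k\phi_{k+1}-tu_k\ =\ \dd_k-N_k(\dd_1,\dots,\dd_{k-1}).
\end{equation}
Here $N_k$ is $T_{k-1}^\dagger$ times the last block row of $(X_{[1,k-1]}-\lambda-\Sigma_1)^{-1}$, and $N_1=0$. Let $P_k$ be the orthogonal projection with kernel
\[
\cu L_{L^3}(\Sigma_k)+\F u_k+\cu L_L(T_k)+\cu L_{W^3}(N_k),
\]
and define the \emph{reduced defects}
\[
\rr_k=P_k(\Gamma_k\phi_k+T_k\phi_{k+1})=P_k\big((V_k+B_k)\phi_k+T_k\phi_{k+1}\big),\qquad B_k=A_k-\lambda-P_k\Sigma_k .
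\]
The matrices $P_k$ and $B_k$ depend only on $V_1,\dots,V_{k-1}$, and $\norm{B_k}+\norm{P_kT_k}\le C$. By \eqref{eq:defect},
\begin{equation}\label{eq:rd}
\norm{\rr_k}\le2W^3\norm\dd,\qquad\dd=(\dd_1,\dots,\dd_m).
\end{equation}
Applied to the interval $[-W^{-2},W^{-2}]$, \eqref{eq:Min} shows that $\dim\cu L_{W^3}(N_k)\le\kappa$ with overwhelming probability. So $\dim\ker P_k\le6\kappa$ with overwhelming probability.

\begin{lem}\label{lem:local}
There is a constant $C$ for which the following event $\Omega$ is overwhelming. There are matrices $S_k$ with $\norm{S_k}\le C$ such that, for all $\phi$ and all $1\le k<m$,
\begin{align}
\norm{\phi_k}&\le C(\norm{\phi_{k+1}}+\norm{\phi_{k+2}}+\norm{\rr_k}+\norm{\dd_{k+1}}),\label{eq:a}\\
\norm{S_k\phi_{k+1}}&\le C(\norm{\phi_k}+\norm{\rr_k}),\label{eq:b1}\\
\norm{(1-S_k)\phi_{k+1}}&\le C(\norm{\phi_{k+2}}+\norm{\rr_k}+\norm{\dd_{k+1}}),\label{eq:b2}\\
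\norm{\phi_m}&\le C(\norm{T_m^\dagger\phi_m}+\norm{\phi_{m+1}}+\norm{\rr_m}).\label{eq:c}
\end{align}
\end{lem}
\begin{proof}
All dimension bounds below hold with overwhelming probability, and only $O(m)$ events are involved.

Let $P'$ be the orthogonal projection with kernel $\cu L_L(V_{k+1})+\cu L_L(T_{k+1})$. The matrix $P'T_k^\dagger$ is independent of $V_k$ and has at least $18\kappa$ singular values $\ge\gamma$. Lemma \ref{lem:block}(3), applied to $V_k$, gives
\[
\norm{\phi_k}\le C\big(\norm{P'T_k^\dagger\phi_k}+\norm{P_k(V_k+B_k)\phi_k}\big).
\]
The two vectors on the right equal $P'(\dd_{k+1}-D_{k+1}\phi_{k+1}-T_{k+1}\phi_{k+2})$ and $\rr_k-P_kT_k\phi_{k+1}$. This proves \eqref{eq:a}. The same argument with $P'=1$ proves \eqref{eq:c}.

Next let $\widehat P$ be the orthogonal projection with kernel $\ker P_k+\cu L_L(V_k)$, of dimension at most $7\kappa$. Both $\widehat P\Gamma_k$ and $\widehat PT_k$ have norm at most $C$, and
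\begin{equation}\label{eq:hat}
\widehat P\Gamma_k\phi_k+\widehat PT_k\phi_{k+1}=\widehat P\rr_k .
\end{equation}
By Lemma \ref{lem:block}(2), $\widehat P\Gamma_k$ has at most $8\kappa$ singular values below $1/L$. Let $\cu Z$ be the span of the corresponding right singular vectors. There is a matrix $\Theta$, with $\norm\Theta\le L$, such that $\Theta\widehat P\Gamma_k$ is the orthogonal projection onto $\cu Z^\perp$.

Let $P''$ be the orthogonal projection with kernel $T_k^\dagger\cu Z+\cu L_L(T_k^\dagger)+\cu L_L(T_{k+1})$, of dimension at most $10\kappa$. By \eqref{eq:hat}, $P''T_k^\dagger\phi_k=P''T_k^\dagger\Theta\widehat P(\rr_k-T_k\phi_{k+1})$. Hence
\begin{equation}\label{eq:second}
P''(V_{k+1}+B'')\phi_{k+1}=P''\dd_{k+1}-P''T_{k+1}\phi_{k+2}-P''T_k^\dagger\Theta\widehat P\rr_k,
\end{equation}
where $B''=A_{k+1}-\lambda-P''T_k^\dagger\Theta\widehat PT_k$ has norm at most $C$.

The matrices $P''$, $B''$ and $\widehat PT_k$ are independent of $V_{k+1}$, and the last has at least $13\kappa$ singular values $\ge\gamma$. Apply Lemma \ref{lem:block}(3) to $V_{k+1}$ and take a left inverse. This gives $Y_1,Y_2$ of norm at most $C$ with
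\[
1=Y_1\widehat PT_k+Y_2P''(V_{k+1}+B'').
\]
Put $S_k=Y_1\widehat PT_k$. Then \eqref{eq:hat} gives \eqref{eq:b1}, and \eqref{eq:second} gives \eqref{eq:b2}.
\end{proof}

For $j\le m-3$ let $\Omega_j\supset\Omega$ be the event that \eqref{eq:a}--\eqref{eq:b2} hold for $k=j,j+1,j+2$, with some $S_k$ of norm at most $C$. It depends only on $V_1,\dots,V_{j+3}$. Define a linear map on $\F^{4W}$ by
\[
\cu H(\phi_j,\phi_{j+1},\phi_{j+2},\phi_{j+3})=(\rr_j,\rr_{j+1},\dd_{j+1},\dd_{j+2}).
\]
It vanishes on solutions. Given $V_1,\dots,V_j$, it is an \emph{affine} function of $(V_{j+1},V_{j+2})$. Label the blocks of a $4W\times4W$ matrix $K$ by $0,1,2,3$. Let $\Delta K$ be the matrix that keeps only the blocks $K_{11},K_{22},K_{33}$.

\begin{lem}\label{lem:obs}
On $\Omega_j$, every Hermitian $K$ satisfies
\[
\norm{K_{ii'}}_2\le C\big(\norm{\Delta K}_2+\norm{\cu HK}_2\big),\qquad 0\le i,i'\le2 .
\]
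\end{lem}
\begin{proof}
Let $\nu=\norm{\Delta K}_2+\norm{\cu HK}_2$ and $S=S_{j+1}$. We apply the inequalities of Lemma \ref{lem:local}, first with $k=j+1$, column by column. From \eqref{eq:b1} on block column $1$ and \eqref{eq:b2} on block column $3$,
\[
\norm{SK_{21}}_2\le C\nu,\qquad\norm{(1-S)K_{23}}_2\le C\nu .
\]
Now apply \eqref{eq:a} to block column $2$, multiplied on the right by $(1-S)^\dagger$. Since $K$ is Hermitian,
\[
\norm{(1-S)K_{21}}_2=\norm{K_{12}(1-S)^\dagger}_2\le C\big(\nu+\norm{K_{32}(1-S)^\dagger}_2\big)\le C\nu .
\]
So $\norm{K_{21}}_2\le C\nu$. Finally, \eqref{eq:a} with $k=j$ bounds $K_{01}$ and $K_{02}$, and then $K_{00}$.
\end{proof}

\section{Fluctuations}\label{sec:fl}
Write $(\Sigma,u)=(\Sigma_{m+1},u_{m+1})$. Call a real $C^1$ function $F$ of the state \emph{admissible} if it has compact support in $\{u\ne0,\ \norm\Sigma\le W^4\}$ and
\[
|F|\le1,\qquad|\di F(\Sigma,u)[\Sigma',u']|\le\tau^{-2}\big(\norm{\Sigma'}+\norm{u'}/\norm u\big).
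\]
This class is invariant under dilations of $u$. Let $\dot F=\di F(\Sigma,u)[0,u]$ be the derivative along those dilations. The main step toward Lemma F is the following.

\begin{prop}\label{prop:key}
In the setting \eqref{eq:setting}, every admissible $F$ satisfies
\[
|\E\dot F(\Sigma,u)|\le C\sqrt{W/M}.
\]
\end{prop}

\subsection{Perturbations as forms on solutions}
Solutions are parametrized by $y=\phi_{m+1}$ and $t$. Explicitly, $(\phi_1,\dots,\phi_m)=\GG\sigma$, where $\GG=(X_{[1,m]}-\lambda-\Sigma_1)^{-1}$ and $\sigma=(tu_1,0,\dots,0,-T_my)$. By \eqref{eq:elim},
\begin{equation}\label{eq:gen}
T_m^\dagger\phi_m=-\Sigma y-tu,\qquad\ip{\sigma,\GG\sigma}\equiv\ip{y,\Sigma y}+2\Re\bar t\ip{u,y}.
\end{equation}
Here $\equiv$ means equality up to a multiple of $|t|^2$.

A Hermitian form $Q$ in $\phi$ restricts on solutions to $Q\equiv\ip{y,Q_\Sigma y}+2\Re\bar t\ip{Q_u,y}$, for a unique pair $(Q_\Sigma,Q_u)$. Put
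\[
\cu D_QF=\di F(\Sigma,u)[Q_\Sigma,Q_u].
\]
Let $\zeta$ be a block diagonal Hermitian matrix, and let $\partial_\zeta$ be the derivative with respect to $(V_1,\dots,V_m)$ in the direction $\zeta$. Since $\partial_\zeta\ip{\sigma,\GG\sigma}=-\ip{\phi,\zeta\phi}$, \eqref{eq:gen} gives
\begin{equation}\label{eq:var}
\partial_\zeta\big(F(\Sigma,u)\big)=-\cu D_\zeta F .
\end{equation}
Suppose that, on solutions, the blocks of $\phi$ entering $Q$ have total norm at most $b(\norm y+\norm{T_m^\dagger\phi_m})$. Then \eqref{eq:gen} also gives, for admissible $F$,
\begin{equation}\label{eq:DQ}
|\cu D_QF|\le\tau^{-2}W^9b^2\norm Q .
\end{equation}

\begin{lem}\label{lem:J}
For each $j\le m$ there is a Hermitian form $J_j$ in $(\phi_j,\phi_{j+1})$, depending only on $V_1,\dots,V_j$, such that $\norm{J_j}_2\le2\norm{T_j}$ and $\cu D_{J_j}F=\dot F$.
\end{lem}
\begin{proof}
If $u_j=0$ then $u=0$, and we take $J_j=0$. Otherwise let $\psi=(\psi_0,\psi_1)$ be the solution of $\Gamma_j\psi_0+T_j\psi_1=u_j$ of least norm. It is orthogonal to the solutions of the homogeneous equation. By \eqref{eq:defect}, a solution $(\phi,t)$ satisfies $\Gamma_j\phi_j+T_j\phi_{j+1}=tu_j$. Therefore
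\[
t=\frac{\ip{\psi,(\phi_j,\phi_{j+1})}}{\norm\psi^2},\qquad
\ip{u_j,\phi_j}=\ip{T_j\psi_1,\phi_j}-\ip{\psi_0,T_j\phi_{j+1}}+t\ip{\psi_0,u_j}.
\]
Define
\[
J_j=\frac2{\norm\psi^2}\Re\Big[\,\overline{\ip{\psi,(\phi_j,\phi_{j+1})}}\,\big(\ip{T_j\psi_1,\phi_j}-\ip{\psi_0,T_j\phi_{j+1}}\big)\Big].
\]
Then $\norm{J_j}_2\le2\norm{T_j}$, and $J_j\equiv2\Re\bar t\ip{u_j,\phi_j}$ on solutions. By \eqref{eq:rec} and \eqref{eq:defect}, solutions satisfy $\ip{u_k,\phi_k}=\ip{u_{k+1},\phi_{k+1}}+t\ip{u_k,\Gamma_k^{-1}u_k}$. Hence $J_j\equiv2\Re\bar t\ip{u,y}$.
\end{proof}

\subsection{Absorbing a form in three blocks}
Let $\E_j$ denote expectation conditional on $V_1,\dots,V_j$.

\begin{lem}\label{lem:step}
Let $j\le m-3$. Let $Q$ be a Hermitian form in $(\phi_j,\phi_{j+1})$ that is a bounded measurable function of $V_1,\dots,V_j$. Then there are a block diagonal Hermitian matrix $\zeta$ in the blocks $j+1,j+2,j+3$, a Hermitian form $Q'$ in $(\phi_{j+3},\phi_{j+4})$, and a real random variable $\Xi$. They depend only on $V_1,\dots,V_{j+3}$ and have these properties.
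\begin{enumerate}
\item On $\Omega_j$ the forms $Q$ and $\zeta+Q'$ agree on solutions.
\item $\norm\zeta_2+\norm{Q'}_2\le C\norm Q_2$ and $\E_j\norm{Q'}_2^2\le\frac14\norm Q_2^2$.
\item $\E_j\Xi=0$ and $\E_j\Xi^2\le CW\norm Q_2^2$.
\item $\E\,\partial_\zeta f=-\E f\Xi$ for every bounded $f(V_1,\dots,V_m)$ that is absolutely continuous on almost every coordinate line and has bounded partial derivatives.
\end{enumerate}
\end{lem}
\begin{proof}
Condition on $V_1,\dots,V_j$. Let $(x_i)$ be the real coordinates of the entries $v_{ab}$, $a\le b$, of the next three blocks.

\emph{Least squares.} For a constant $\epsilon\in(0,1)$, let $K$ be the Hermitian $4W\times4W$ solution of
\begin{equation}\label{eq:ridge}
\epsilon K+\Delta K+\tfrac12\big(\cu H^\dagger\cu HK+K\cu H^\dagger\cu H\big)=Q .
\end{equation}
The operator on the left is positive definite, so $K$ exists and is smooth in $(x_i)$. Put $\xi=\Delta K$. On solutions $Q=\xi+\epsilon K$. Pairing \eqref{eq:ridge} with $K$ gives
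\[
\epsilon\norm K_2^2+\norm\xi_2^2+\norm{\cu HK}_2^2=\tr KQ .
\]
So $\norm K_2+\norm{\cu HK}_2\le C_\epsilon\norm Q_2$ always. On $\Omega_j$, Lemma \ref{lem:obs} gives $\tr KQ\le C\norm Q_2(\tr KQ)^{1/2}$. Hence, with $C$ independent of $\epsilon$,
\begin{equation}\label{eq:eK}
\norm{\epsilon K}_2^2\le C\epsilon\norm Q_2^2\qquad\text{on }\Omega_j .
\end{equation}

Let $K'$ and $\cu H'$ be the derivatives in some direction. Differentiating \eqref{eq:ridge} and pairing with $K'$ gives
\[
\epsilon\norm{K'}_2^2+\norm{\cu HK'}_2^2\le\norm{K'}_2\norm{\cu H'^\dagger\cu HK}_2+\norm{\cu HK'}_2\norm{\cu H'K}_2 .
\]
Thus $\norm{K'}_2\le C_\epsilon(\norm{\cu H'^\dagger\cu HK}_2+\norm{\cu H'K}_2)$. The derivatives $E_i=\partial V/\partial x_i$ of one Wigner block satisfy $\sum_iE_i^2\le2$. We draw two conclusions, valid for all values of the three blocks $\mathbf V=V_{j+1}\oplus V_{j+2}\oplus V_{j+3}$:
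\begin{align}
\norm\xi_2^2+\sum_i\norm{\partial_i\xi}_2^2&\le C_\epsilon\norm Q_2^2,\label{eq:sob}\\
\norm{\xi(\mathbf V)-\xi(\mathbf V')}_2&\le C_\epsilon\min(1,\norm{\mathbf V-\mathbf V'})\norm Q_2 .\label{eq:lip}
\end{align}

\emph{The entries that can be moved.} Let $\rho$ stand for $h$ or $g$. By lower semicontinuity there are functions $\rho_0\in C_c^\infty$ with $0\le\rho_0\le\rho$, supported in $\{\rho>0\}$, for which $\int(\rho-\rho_0)\le\delta$ with $\delta$ arbitrarily small. On the support of $\rho_0$ the density $\rho$ is bounded below. To an entry with value $v$ attach the weight $\chi=\rho_0(v)/\rho(v)\in[0,1]$, and give the transposed entry the same weight. Let $\zeta=\chi\circ\xi$ be the entrywise product.

To estimate $\xi-\zeta$, attach to each entry a variable $\pi\in\{0,1\}$ with $\Pr(\pi=1\,|\,v)=\chi$, independently for different entries. Let $v^\circ=v$ if $\pi=1$. If $\pi=0$, let $v^\circ$ be a fresh sample from $\rho_0/\int\rho_0$. Then $v'=v^\circ-\E v^\circ+\E v$ is independent of $\pi$. The difference $v-v'$ is centered. As $\delta\to0$ it tends to zero in $L^4$ for off-diagonal entries, and in $L^2$ for diagonal ones.

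Form $\mathbf V'$ from the $v'$. By \eqref{eq:Lat} and the bound on the diagonal part stated after it, $\E\norm{\mathbf V-\mathbf V'}\to0$ as $\delta\to0$, uniformly in $W$. Since $\xi(\mathbf V')$ is independent of the $\pi$, \eqref{eq:lip} gives
\begin{equation}\label{eq:frozen}
\begin{split}
\E_j\norm{\xi-\zeta}_2^2&\le\E_j\norm{(1-\pi)\circ\xi(\mathbf V)}_2^2\\
&\le2\E_j\norm{(1-\pi)\circ\xi(\mathbf V')}_2^2+2\E_j\norm{\xi(\mathbf V)-\xi(\mathbf V')}_2^2\\
&\le C_\epsilon\big(\delta+\E\norm{\mathbf V-\mathbf V'}\big)\norm Q_2^2 .
\end{split}
\end{equation}

\emph{The remainder.} On solutions $Q-\zeta=\epsilon K+(\xi-\zeta)$. Consider the vectors $(\phi_j,\dots,\phi_{j+4})$ with $\rr_k=\dd_{k+1}=0$ for $k=j,j+1,j+2$. On $\Omega_j$, \eqref{eq:a} shows that for them $(\phi_j,\dots,\phi_{j+3})$ is a linear function of $(\phi_{j+3},\phi_{j+4})$, of norm at most $C$. Extend this function by zero on the orthogonal complement of its domain, and substitute it into $\epsilon K+(\xi-\zeta)$. This defines $Q'$ on $\Omega_j$. Off $\Omega_j$ put $Q'=0$.

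Property (1) is now clear. Property (2) follows from \eqref{eq:eK} and \eqref{eq:frozen}, on choosing first $\epsilon$ and then $\delta$ small. From now on $\epsilon$ and the functions $\rho_0$ are fixed.

\emph{Integration by parts.} We have $\partial_\zeta=\sum_i\chi_i\eta_i\partial_i$. Here $\eta_i$ is $\sqrt W$ times the $i$-th real coordinate of $\xi$, and $\chi_i$ is the weight of the entry containing $x_i$. Put
\[
\partial_i^\rho\eta=\frac{\partial_i(\rho_0\eta)}{\rho}=\chi_i\partial_i\eta+\frac{\partial_i\rho_0}{\rho}\,\eta,\qquad\Xi=\sum_i\partial_i^\rho\eta_i,
\]
with $\rho,\rho_0$ evaluated at that entry. Both coefficients are bounded. Integration by parts in $x_i$ against the compactly supported $\rho_0$ gives (4), and also $\E_j\Xi=0$. If $x_i$ and $x_{i'}$ belong to different entries, two such integrations give
\[
\E_j\big[\partial_i^\rho\eta_i\;\partial_{i'}^\rho\eta_{i'}\big]=\E_j\big[\chi_i\chi_{i'}\,\partial_{i'}\eta_i\,\partial_i\eta_{i'}\big].
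\]
Each entry has at most two coordinates, so Cauchy--Schwarz handles the remaining terms. By \eqref{eq:sob},
\[
\E_j\Xi^2\le C\,\E_j\Big[\sum_i\eta_i^2+\sum_{i,i'}(\partial_{i'}\eta_i)^2\Big]\le CW\norm Q_2^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
For $l=1,\dots,2M+1$ define a form in the blocks $3l-2$ and $3l-1$ by
\[
Q_l=Q_{l-1}'+1_{l\le M}\,J_{3l-2},\qquad Q_0'=0 .
\]
Here $\zeta_l,Q_l',\Xi_l$, for $l\le2M$, are obtained from $Q_l$ by Lemma \ref{lem:step}. The numbers $a_l=(\E\norm{Q_l}_2^2)^{1/2}$ satisfy $a_l\le\frac12a_{l-1}+2\cdot1_{l\le M}\norm{T_{3l-2}}$. By \eqref{eq:setting},
\[
\sum_la_l^2\le CM,\qquad a_{2M+1}\le C2^{-M}\sqrt M .
\]
Put $\zeta=\sum_l\zeta_l$ and $\Xi=\sum_l\Xi_l$. Then $\E\norm\zeta_2^2\le CM$. The $\Xi_l$ are martingale differences, so $\E\Xi^2\le CWM$.

On $\Omega$ the forms $\sum_{l\le M}J_{3l-2}$ and $\zeta+Q_{2M+1}$ agree on solutions. By \eqref{eq:var} and Lemma \ref{lem:J},
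\begin{equation}\label{eq:tele}
M\dot F=-\partial_\zeta F+\cu D_{Q_{2M+1}}F\qquad\text{on }\Omega .
\end{equation}
The form $Q_{2M+1}$ involves only $\phi_m$ and $\phi_{m+1}$. By \eqref{eq:c} and \eqref{eq:DQ}, the integral over $\Omega$ of the absolute value of the last term is at most $C\tau^{-2}W^9a_{2M+1}=o(1)$.

A cutoff is needed to control the derivatives off $\Omega$. Let
\[
\mathfrak s=\inf\big\{\norm\dd+\norm{T_m^\dagger\phi_m}+\norm{\phi_{m+1}}\ :\ \norm\phi=1,\ t\in\F\big\}.
\]
This is a $1$-Lipschitz function of $V_1\oplus\dots\oplus V_m$ in operator norm. By \eqref{eq:c}, \eqref{eq:a} and \eqref{eq:rd}, there is $\mathfrak s_0=\e^{-CM}$ such that $\mathfrak s>2\mathfrak s_0$ on $\Omega$. Put
\[
f=\min\big(1,(\mathfrak s/\mathfrak s_0-1)_+\big)\,F(\Sigma,u).
\]
On $\Omega$ we have $\partial_\zeta f=\partial_\zeta F$. By \eqref{eq:DQ} with $b=1/\mathfrak s_0$, the derivative of $f$ in any direction of operator norm one is at most $\e^{CM}$ almost everywhere.

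On almost every coordinate line $(\Sigma,u)$ is a rational function, and $F(\Sigma,u)$ vanishes near its poles. So $f$ is absolutely continuous on such lines, and Lemma \ref{lem:step}(4) gives $\E\,\partial_\zeta f=-\E f\Xi$. From \eqref{eq:tele} and $|\dot F|\le\tau^{-2}$,
\[
M|\E\dot F|\le\E|\Xi|+\e^{CM}\Pr(\Omega^c)^{1/2}+o(1)\le C\sqrt{WM}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma F}\label{sec:prF}
We return to random hopping. Consider one smoothed window, started from an arbitrary state. Let $\mu$ be the law of the final state, restricted to $\{u\ne0\}$, and let $\mu^\theta$ be its image under $u\mapsto\e^\theta u$. We first show that, in the total variation norm,
\begin{equation}\label{eq:TV}
\norm{\mu-\mu^\theta}\le\tfrac14\qquad\text{for }\theta=c\sqrt{M/W}.
\end{equation}

Condition on the first diagonal block and on all the hopping blocks of the window. With probability at least $0.99-o(1)$, the remaining $m$ blocks satisfy \eqref{eq:setting}. This follows from Assumption \ref{ass:T}, Markov's inequality and Lemma \ref{lem:block}(2).

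Let $F_0$ be continuous, with $|F_0|\le1$ and compact support in $\{u\ne0,\ \norm\Sigma<W^3\}$. Let $F(\Sigma,u)$ be the average of $F_0$ over the smoothing \eqref{eq:smooth}. Any variation $[\Sigma',u']$ of the state is the first order term of
\[
\big((1+Y)^\dagger\Sigma(1+Y)+Y',\ (1+Y)^\dagger u\big),\qquad\norm Y=\frac{\norm{u'}}{\norm u},\quad\norm{Y'}\le\norm{\Sigma'}+2\norm\Sigma\norm Y .
\]
It is absorbed by the change of integration variables $(U,\tau Z')\mapsto((1+Y)U,\ \tau Z'+U^\dagger Y'U)$. The derivative then falls on the smooth density of $(Z,Z')$ and on the Jacobian, at a cost of $W^{O(1)}/\tau$. So $F$ is admissible.

Apply Proposition \ref{prop:key} to the dilates of $F$ and integrate. This gives
\[
\Big|\int F_0\,\di(\mu-\mu^\theta)\Big|\le C\theta\sqrt{W/M}+0.02+o(1).
\]
By Lemma W, the set $\{\norm\Sigma\ge W^3\}$ has mass $o(1)$ under both measures. This proves \eqref{eq:TV}.

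Now take $p=\ell/(6M+2)$ windows, and let $(\Sigma^{(i)},u^{(i)})$ be the state after the $i$-th. Put
\[
\omega_i=\big(\Sigma^{(i)},u^{(i)}/\norm{u^{(i)}}\big),\qquad\alpha_i=\log\big(\norm{u^{(i)}}/\norm{u^{(i-1)}}\big),
\]
with $\omega_i=(\Sigma^{(i)},0)$ and $\alpha_i=0$ if $u^{(i)}=0$. The recursion is linear in $u$, so the law of $(\omega_i,\alpha_i)$ given the past depends only on $\omega_{i-1}$. Let $\cu G$ be generated by the initial state, all the $\omega_i$, and the functions $w,\Phi$. Given $\cu G$ the $\alpha_i$ are independent, with laws $\nu_i$ determined by $(\omega_{i-1},\omega_i)$. Moreover $w$ is $\cu G$-measurable, and $\Phi=\norm{u^{(0)}}\Phi(\omega_p)\prod_i\e^{\alpha_i}$.

Call the window $i$ \emph{good} if $u^{(i)}=0$, or if $\nu_i$ and its translate by $\theta$ differ by at most $1$ in total variation norm. By \eqref{eq:TV} and Markov's inequality, each window is good with probability at least $3/4$, given the past. By Azuma's inequality, the number $p'$ of good windows satisfies $\Pr(p'\le p/2)\le\e^{-p/8}$.

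In a good window with $u^{(i)}\ne0$, every half-open interval $I$ of length $\theta$ has $\nu_i(I)\le3/4$. Indeed $\nu_i(I)-\nu_i(I+\theta)\le\frac12$ and $\nu_i(I)+\nu_i(I+\theta)\le1$. It follows that
\[
\int\e^{r\alpha}\di\nu_i\le\e^{-c\theta^2}\Big(\int\e^{s\alpha}\di\nu_i\Big)^{r/s}.
\]
To see this when the last integral is finite, translate $\nu_i$ so that it equals one. Then integrate the inequality $1+\frac rs(\e^{s\alpha}-1)-\e^{r\alpha}\ge c\min(\alpha^2,1)$.

If some $u^{(i)}$ vanishes, then $\Phi=0$. In all cases, therefore,
\[
\E(\Phi^r\,|\,\cu G)\le\e^{-c\theta^2p'}\,\E(\Phi^s\,|\,\cu G)^{r/s}.
\]
Multiply by $w$ and apply H\"older's inequality:
\[
\E\,w\Phi^r\le\big(\E\,w\,\e^{-c\theta^2p'}\big)^{1-r/s}\big(\E\,w\Phi^s\big)^{r/s}.
\]
Split the first expectation according to whether $p'>p/2$. Since $\theta^2p\ge c\ell/W$ and $p\ge c\ell/M$, this gives \eqref{eq:F}. \qed

\section{Ensembles}\label{sec:ens}
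\subsection{Diagonal blocks}
A density that is continuous almost everywhere agrees almost everywhere with its lower semicontinuous envelope. So Assumption \ref{ass:V} admits Gaussian and uniform laws. More generally it admits any bounded, almost everywhere continuous densities with the stated moments.

Apart from lower semicontinuity, the conditions on $h$ and $g$ are those of \cite[Assumption~4]{Sch}. Lower semicontinuity follows in turn from the fluctuation regularity of \cite[Assumption~2]{Sch}. That condition requires, for arbitrarily large $W$ and with probability bounded below, that the density of the whole block vary by at most a fixed factor near $V$. Let $g_*\le g\le g^*$ be the lower and upper semicontinuous envelopes of $g$. Then $\prod_{a<b}(g_*/g^*)(v_{ab})$ stays bounded away from zero with probability bounded below. The factors are independent, identically distributed and at most one, so they equal one almost surely. Hence $g=g_*$ almost everywhere, and the same argument applies to $h$.

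\subsection{Hopping}
\begin{prop}\label{prop:hop}
In each of the following cases Assumption \ref{ass:T} holds, with constants depending only on $\Lambda_0$.
\begin{enumerate}
\item The $T_k$ are deterministic, with $\norm{T_k}\le\Lambda_0$ and $\tr T_k^\dagger T_k\ge W/\Lambda_0$.
\item The entries of the $\sqrt WT_k$ are centered and independent of each other and of the $V_k$. Their fourth moments are at most $\Lambda_0$, and $\E\tr T_k^\dagger T_k\ge W/\Lambda_0$.
\end{enumerate}
\end{prop}
\begin{proof}
In case (1) at least $(\Lambda_0^{-1}-\gamma^2)W/\Lambda_0^2$ singular values are $\ge\gamma$. This suffices for small $\gamma$.

In case (2) we use the Hoffmann-J{\o}rgensen inequality \cite[Theorem 6.20]{LT}, which gives $\E\norm{T_k}^2\le C(\E\norm{T_k})^2+C\,\E\max_{a,b}|(T_k)_{ab}|^2$. The right side is bounded, by \eqref{eq:Lat} and the fourth moment condition. The variance of $\tr T_k^\dagger T_k$ is also bounded. So with probability at least $1/2$, $T_k$ satisfies the conditions of case (1) with a larger constant.

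For small $\gamma$, the expected number of singular values $\ge\gamma$ is therefore at least $21\kappa$. For large $\Lambda$, the expected number above $\Lambda$ is at most $\kappa/2$. Each count changes by at most one when a row is resampled, so its variance is at most $W$ by the Efron--Stein inequality. Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Summary}
Theorems \ref{thm:res} and \ref{thm:vec} hold for Wigner blocks with bounded, almost everywhere continuous densities and the stated moments, with hopping as in Proposition \ref{prop:hop}. By conditioning, they also hold for arbitrarily correlated hopping that is independent of the $V_k$ and obeys the bounds of case (1) almost surely.

Case (2) contains the nonzero triangular blocks of \cite[Assumption~5]{Sch}. The final theorem of \cite{Sch} treats Gaussian entries, entries with $\alpha$-H\"older log-density, and uniform entries, with $\mu=8$, $5+4/\alpha$ and $9$ respectively. All three exponents are thus replaced by $\mu=2$. The finitely many widths below $W_0$ are covered, on compact energy intervals, by that theorem itself.

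\appendix
\section{A lemma on one Wigner block}
We prove Lemma \ref{lem:block}, starting from a small ball estimate. Let $y\in\F^{W'}$, with $W'\le W$, have independent coordinates with densities at most $(C\sqrt W)^\beta$. If $\cu N$ is a fixed subspace of codimension $d\ge1$, then
\begin{equation}\label{eq:ball}
\Pr(\dist(y,\cu N)\le\epsilon)\le C^W\epsilon^{\beta d}.
\end{equation}
To see this, let $O$ be a $d\times W'$ matrix with orthonormal rows and kernel $\cu N$. By the Cauchy--Binet formula, some $d\times d$ minor of $O$ has modulus at least $2^{-W/2}$. Conditioning on the coordinates outside that minor shows that $Oy$ has density at most $2^{\beta W/2}(C\sqrt W)^{\beta d}$. A ball of radius $\epsilon$ in $\F^d$ has volume at most $(C\epsilon/\sqrt d)^{\beta d}$, and $(W/d)^d\le\e^W$. This gives \eqref{eq:ball}.

\emph{Part (1).} The number of entries with $|v_{ab}|>W^{2/5}$ has mean $O(W^{2/5})$. By Chernoff's bound they occupy at most $\kappa$ rows, with overwhelming probability. Replace them by zero. The off-diagonal $v_{ab}$ acquire means $O(W^{-6/5})$, so by \eqref{eq:Lat} the truncated matrix has expected norm at most $C$.

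Talagrand's inequality \cite[Theorem 2.1.13]{Tao} states that a convex $1$-Lipschitz function of independent variables bounded by $b$ exceeds its mean by $t$ with probability at most $C\e^{-ct^2/b^2}$. Here $b=W^{-1/10}$. So for large $L$ the following event is overwhelming:
\begin{equation}\label{eq:rows}
\text{there is a set $\cu J$ of at most $\kappa$ rows whose deletion leaves $V$ with norm $\le L$.}
\end{equation}
This implies (1).

\emph{Part (2).} Let $H$ consist of the first $W-\lfloor\kappa/2\rfloor$ columns of $V+B$. Let $\delta_a$ be the distance from its column $a$ to the span of its other columns. Deleting row $a$ can only decrease this distance. After the deletion, column $a$ is independent of the others, and their span has codimension at least $\lfloor\kappa/2\rfloor$.

By \eqref{eq:ball} there is a constant $\epsilon>0$ such that all $\delta_a\ge\epsilon$ with probability at least $1-W\e^{-W}$. Then $\tr(H^\dagger H)^{-1}=\sum_a\delta_a^{-2}\le W/\epsilon^2$. For large $L$, therefore, at most $\kappa/2$ singular values of $H$ lie below $1/L$. So $V+B$ is bounded below by $1/L$ on a subspace of codimension at most $\kappa$.

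\emph{Part (3).} Let $\cu E$ be the span of the right singular vectors of $Y$ with singular value below $\gamma$. Then $\dim\cu E\le\operatorname{rank}P-3\kappa$ and $\dist(z,\cu E)\le\norm{Yz}/\gamma$. It suffices to exclude, for a small constant $\epsilon$, unit vectors $z$ with $\dist(z,\cu E)\le\epsilon$ and $\norm{P(V+B)z}\le\epsilon$.

Such a $z$ lies within $3\epsilon$ of a point $z_0$ of a fixed $\epsilon$-net of the unit sphere of $\cu E$. The net has at most $(3/\epsilon)^{\beta\dim\cu E}$ points. Let $\cu J'$ index the $\lfloor\kappa\rfloor$ largest coordinates of $z_0$, so that $\sum_{a\in\cu J'}|z_0(a)|^2\ge\gamma/2$. On the event \eqref{eq:rows},
\begin{equation}\label{eq:net}
\dist\big((V+B)z_0,\ \ker P+\F^{\cu J\cup\cu J'}\big)\le C_b\epsilon .
\end{equation}

Fix $z_0$ and a deterministic set $\cu J$ of at most $\kappa$ rows. The distance in \eqref{eq:net} depends only on the coordinates of $(V+B)z_0$ outside $\cu J'$. Condition on all entries of $V$ except those joining $\cu J'$ to its complement. These coordinates are then independent.

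The theorem of Bobkov and Chistyakov \cite{BC} states that, for independent random vectors $y_i$ in $\R^\beta$, the suprema $\mathsf M$ of the densities satisfy $\mathsf M(\sum_iy_i)^{-2/\beta}\ge\e^{-1}\sum_i\mathsf M(y_i)^{-2/\beta}$. So the coordinates have densities at most $(C\sqrt W)^\beta$. The subspace in \eqref{eq:net} has codimension at least $\dim\cu E+\kappa$. By \eqref{eq:ball}, the event \eqref{eq:net} has probability at most $C_b^W\epsilon^{\beta(\dim\cu E+\kappa)}$.

Summing over $z_0$ and over the at most $2^W$ sets $\cu J$ gives $C_b^W\epsilon^{\beta\kappa}$, with a larger $C_b$. This is below $\e^{-W}$ for small $\epsilon$. \qed

\begin{thebibliography}{99}
\bibitem{AW} M.~Aizenman and S.~Warzel, \emph{Random operators}, Graduate Studies in Mathematics 168, Amer. Math. Soc., 2015.
\bibitem{BHS} J.~Bellissard, P.~Hislop and G.~Stolz, \emph{Correlation estimates in the Anderson model}, J. Stat. Phys. \textbf{129} (2007), 649--662.
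\bibitem{BC} S.~Bobkov and G.~Chistyakov, \emph{Bounds on the maximum of the density for sums of independent random variables}, J. Math. Sci. \textbf{199} (2014), 100--106.
\bibitem{CMI} G.~Casati, L.~Molinari and F.~Izrailev, \emph{Scaling properties of band random matrices}, Phys. Rev. Lett. \textbf{64} (1990), 1851--1854.
\bibitem{CS} N.~Chen and C.~Smart, \emph{Random band matrix localization by scalar fluctuations}, arXiv:2206.06439.
\bibitem{CPSS} G.~Cipolloni, R.~Peled, J.~Schenker and J.~Shapiro, \emph{Dynamical localization for random band matrices up to $W\ll N^{1/4}$}, Comm. Math. Phys. \textbf{405} (2024); arXiv:2206.05545.
\bibitem{CGK} J.-M.~Combes, F.~Germinet and A.~Klein, \emph{Generalized eigenvalue-counting estimates for the Anderson model}, J. Stat. Phys. \textbf{135} (2009), 201--216.
\bibitem{D1} R.~Drogin, \emph{Localization of one-dimensional random band matrices}, arXiv:2508.05802.
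\bibitem{D2} R.~Drogin, \emph{Quantitative Furstenberg theory for large random matrices}, arXiv:2608.22543.
\bibitem{ER} L.~Erd\H{o}s and V.~Riabov, \emph{The zigzag strategy for random band matrices}, arXiv:2506.06441.
\bibitem{FM} Y.~Fyodorov and A.~Mirlin, \emph{Scaling properties of localization in random band matrices: a $\sigma$-model approach}, Phys. Rev. Lett. \textbf{67} (1991), 2405--2409.
\bibitem{HM} M.~Hairer and J.~Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. \textbf{164} (2006), 993--1032.
\bibitem{Lat} R.~Lata{\l}a, \emph{Some estimates of norms of random matrices}, Proc. Amer. Math. Soc. \textbf{133} (2005), 1273--1282.
\bibitem{LT} M.~Ledoux and M.~Talagrand, \emph{Probability in Banach spaces}, Springer, 1991.
\bibitem{PSSS} R.~Peled, J.~Schenker, M.~Shamis and S.~Sodin, \emph{On the Wegner orbital model}, Int. Math. Res. Not. (2019), 1030--1058.
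\bibitem{RV} M.~Rudelson and R.~Vershynin, \emph{No-gaps delocalization for general random matrices}, Geom. Funct. Anal. \textbf{26} (2016), 1716--1776.
\bibitem{Sch} J.~Schenker, \emph{Eigenvector localization for random band matrices with power law band width}, Comm. Math. Phys. \textbf{290} (2009), 1065--1097; arXiv:0809.4405.
\bibitem{Tao} T.~Tao, \emph{Topics in random matrix theory}, Graduate Studies in Mathematics 132, Amer. Math. Soc., 2012.
\bibitem{YY} H.-T.~Yau and J.~Yin, \emph{Delocalization of one-dimensional random band matrices}, arXiv:2501.01718.
\bibitem{Yin} J.~Yin, \emph{The localization scale of the block Anderson model in one dimension at arbitrary coupling and volume}, arXiv:2611.09776.
\end{thebibliography}
\end{document}
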